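\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Qc}{\mathcal{Q}_{\mathrm{c}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Two-outcome experiments and quantum correlations]
{Two-outcome experiments and \\ the characterization of quantum correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
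Five principles have been proposed to explain the limits of quantum nonlocality:
nontrivial communication complexity, no advantage for nonlocal computation,
information causality, macroscopic locality and local orthogonality.
We prove that they do not characterize bipartite quantum correlations, even when
they are imposed together on a theory that contains all quantum correlations.
More precisely, we construct a box with no commuting-operator model such that
every experiment with copies of this box and shared entanglement has quantum
statistics as soon as one party has only two outcomes.
The theory generated by the box can be placed inside any prescribed level of the
Navascu\'es--Pironio--Ac\'in hierarchy.
The same construction shows that complete contractivity of a quantum dynamical map
does not imply CP-divisibility.
\end{abstract}

\maketitle

\section{Introduction}

A {\em box} is a family of probability distributions $P(a,b|x,y)$, with finite sets of inputs $x,y$
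and outputs $a,b$, such that the marginal of $a$ does not depend on $y$ and the marginal of $b$
does not depend on $x$.
The pair $(x,a)$ belongs to Alice and the pair $(y,b)$ to Bob.
A box is {\em deterministic} if $a$ is a function of $x$ and $b$ is a function of $y$,
and {\em local} if it is a convex combination of deterministic boxes.
We write $\Qc$ for the set of boxes of the form
\begin{equation}\label{quantum-eq}
P(a,b|x,y)=\langle\psi ,A_{a|x}B_{b|y}\psi\rangle ,
\end{equation}
where $\psi$ is a unit vector in a Hilbert space, $(A_{a|x})_a$ and $(B_{b|y})_b$ are projective
measurements, and every $A_{a|x}$ commutes with every $B_{b|y}$.
We write $\Q$ for the subset obtained when the two parties act on the two factors of a
finite-dimensional tensor product, and $\Q^k$ for the $k$th level of the
Navascu\'es--Pironio--Ac\'in hierarchy \cite{NPA} (see Definition~\ref{NPA-def}).
Thus $\Q\subseteq\Qc =\bigcap_k\Q^k$.

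Since the work of Popescu and Rohrlich \cite{PR}, a central problem has been to single out the
quantum boxes by principles that do not mention Hilbert spaces.
The main proposals are nontrivial communication complexity \cite{BBLMTU},
no advantage for nonlocal computation \cite{LPSW}, information causality \cite{IC},
macroscopic locality \cite{NW} and local orthogonality \cite{LO}.
We call them {\em the five principles}.
They are conditions on sets of boxes that are closed under {\em wirings}, that is, under using
several boxes locally, with the outputs of some determining the inputs of others (see \cite{LVN}).
Four of them are known to be insufficient even in combination.

\begin{theorem}[Navascu\'es, Guryanova, Hoban and Ac\'in \cite{NGHA}]\label{NGHA-th}
The set of almost quantum boxes, which contains $\Q^2$ and is strictly larger than $\Qc$,
is closed under wirings and satisfies nontrivial communication complexity,
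no advantage for nonlocal computation, macroscopic locality and local orthogonality.
\end{theorem}

We state the remaining principle in a strong form, which allows a noisy channel \cite{MP}
and correlated data \cite{JGM}.

\begin{definition}\label{IC-def}
Let $X=(X_1 ,\ldots ,X_n )$ be a random vector with finitely many values.
Alice enters $X$ into a box $R$ and sends her output $M$ through a classical channel.
Bob receives $M'$ and, when asked about $X_i$, enters $(i,M')$ into $R$ and obtains an output $Y_i$.
A set of boxes that is closed under wirings satisfies {\em information causality} if
\begin{equation}\label{IC-ineq}
\sum_{i=1}^n I(X_i :Y_i M'\mid X_1 ,\ldots ,X_{i-1})\leq I(M:M')
\end{equation}
for every such $R$ in the set, every $X$ and every channel.
\end{definition}

For independent $X_i$ and a message of $m$ bits, \eqref{IC-ineq} implies the original
inequality $\sum_i I(X_i :Y_i )\leq m$ of \cite{IC}.

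Numerical evidence in \cite{NGHA} indicated that almost quantum boxes satisfy information causality too.
This would have shown that the five principles are insufficient in combination.
However, Das Bhowmik and Banik \cite{DB} recently found almost quantum boxes that violate it, and
Chaturvedi and Paw{\l}owski \cite{CP} found violations in every $\Q^k$.
In the other direction, information causality is insufficient by itself.

\begin{theorem}[Pompili and Weilenmann \cite{PW}]\label{PW-th}
There is a box $P^*\notin\Qc$ with three inputs and two outputs per party such that
information causality holds for all protocols that use finitely many boxes from the convex hull
of $P^*$ and the local boxes.
\end{theorem}

The box $P^*$ is not almost quantum (see \cite{CP}), and the protocols in Theorem~\ref{PW-th}
have no access to entanglement.
These results therefore leave two possibilities open.
The five principles might characterize $\Qc$ when they are imposed together.
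Or they might do so among theories that contain $\Q$, as any theory of nature is expected to,
because a postquantum box could be harmless alone and violate a principle when it is combined with entanglement.

We exclude both possibilities by showing that postquantum nonlocality can be invisible
to all two-outcome experiments.
For a box $P$, let $\W (P)$ be the set of boxes that Alice and Bob can produce without communication
from finitely many copies of $P$, shared in either orientation, and a finite-dimensional quantum state.
Each party may interleave quantum measurements and uses of the boxes in any adaptive order
(see Section~\ref{lift-sec}).
The set $\W (P)$ is convex and closed under wirings, and it contains $P$ and $\Q$.

\begin{theorem}\label{main-th}
For every positive integer $k$, there is a box $P$ with the following properties.
\begin{enumerate}
\item[$\mathrm{(i)}$]
Every box in $\W (P)$ in which one of the parties has only two outputs belongs to $\Q$.
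\item[$\mathrm{(ii)}$]
$\W (P)\subseteq\Q^k$.
\item[$\mathrm{(iii)}$]
$P\notin\Qc$.
\end{enumerate}
\end{theorem}

In $\mathrm{(i)}$ there is no restriction on the number of copies, on the numbers of inputs,
or on the number of outputs of the other party.
We will see that $\mathrm{(i)}$ controls one-way communication with messages of any length.
This gives the following consequence.

\begin{corollary}\label{main-coro}
There is a convex set $\mathcal{S}$ of boxes, closed under wirings and under exchange of the parties,
such that $\Q\subseteq\mathcal{S}\not\subseteq\Qc$ and the following hold.
\begin{enumerate}
\item[$\mathrm{(i)}$]
$\mathcal{S}$ satisfies all of the five principles.
\item[$\mathrm{(ii)}$]
Let $\delta\in (0,1)$.
For every one-way protocol that uses boxes from $\mathcal{S}$ and a message of $m$ bits,
there is a one-way protocol that uses only entanglement and
$m+\lceil\log_2 \lceil\ln (1/\delta )\rceil\rceil$ bits, and that reproduces the distribution of
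the receiver's output within total variation distance $\delta$ on every pair of inputs.
\end{enumerate}
\end{corollary}

The operator inequality behind Theorem~\ref{main-th} also settles a question about open quantum systems.
A continuous family $(\Lambda_t )$ of quantum channels with $\Lambda_0 =\id$ is {\em CP-divisible} if
for all $s\leq t$ there is a channel $V$ with $\Lambda_t =V\Lambda_s$.
It is {\em completely contractive} if $t\mapsto\| (\Lambda_t \otimes\id_n )(X)\|_1$ is nonincreasing
for every $n$ and every Hermitian $X$.
The first property implies the second.
Chru\'sci\'nski, Rivas and St{\o}rmer \cite{CRS} left open whether the converse holds
for noninvertible $\Lambda_t$.
It does for qubits \cite{CC}, and Rivas \cite{Ri} disproved the analogous statement without the ancilla.

\begin{theorem}\label{divisible-th}
There is a completely contractive family of channels on the $7\times 7$ matrices that is not CP-divisible.
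\end{theorem}

\begin{remark}
All boxes in this paper are bipartite, and they are accessed only through their classical inputs and outputs.
For three parties, the insufficiency of bipartite principles was shown in \cite{GWAN}.
Corollary~\ref{main-coro}~$\mathrm{(ii)}$ makes no claim about interactive protocols.
The distinction between two-outcome decision problems and general ones, which underlies both of our theorems,
goes back to Blackwell's comparison of statistical experiments \cite{Bl}.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{lift-sec} gives a condition on a single copy of a box that implies
Theorem~\ref{main-th}~$\mathrm{(i)}$.
Section~\ref{box-sec} verifies it for a family of boxes obtained by perturbing a local box at one pair of inputs.
Theorem~\ref{main-th} and Corollary~\ref{main-coro} are proved in Section~\ref{proof-sec},
and Theorem~\ref{divisible-th} in Section~\ref{divisible-sec}.

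\section{A single-copy condition for two-outcome experiments}\label{lift-sec}

We begin with a precise description of $\W (P)$.

\begin{definition}
A {\em strategy} for a party who holds $n$ boxes and a finite-dimensional Hilbert space $\mathcal{H}$
is a finite rooted tree.
Each vertex carries a subspace of $\mathcal{H}$ and a set of unused boxes.
At the root these are $\mathcal{H}$ and the set of all $n$ boxes.
Every vertex that is not a leaf is of one of two kinds.
\begin{enumerate}
\item[(a)]
At a {\em measurement vertex}, the subspaces of the children form an orthogonal decomposition
of the subspace of the vertex, and the unused boxes do not change.
\item[(b)]
At a {\em box vertex}, a specified input is entered into a specified unused box, which then becomes used.
The children are indexed by the possible outputs, and the subspace does not change.
\end{enumerate}
At a leaf all boxes have been used, and the leaf is labelled by an output of the party.
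\end{definition}

A leaf $\ell$ of a strategy of Alice determines the projection $\Pi_{\ell}$ onto its subspace,
and an input $x_j (\ell )$ and an output $a_j (\ell )$ for the $j$th box.
We use similar notation for Bob.
If the parties share boxes $P_1 ,\ldots ,P_n$ and a unit vector $\psi\in\mathcal{H}_A \otimes\mathcal{H}_B$,
then they reach the leaves $\ell$ and $\ell'$ with probability
\begin{equation}\label{leaf-eq}
\langle\psi ,(\Pi_{\ell}\otimes\Pi_{\ell'})\psi\rangle
\prod_{j=1}^n P_j \bigl( a_j (\ell ),b_j (\ell')\,\big|\, x_j (\ell ),y_j (\ell')\bigr) .
\end{equation}
The set $\W (P)$ consists of the boxes obtained by assigning a strategy to each input of each party,
where each $P_j$ is either $P$ or the box $P^{\top}$ obtained by exchanging the parties.
We call $P$ {\em symmetric} if $P^{\top}=P$.

This description covers mixed states, shared randomness and general quantum instruments.
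Indeed, we can purify the state and implement each instrument by a unitary that involves fresh ancillas,
followed by the reading of a register that is never touched again.
Pulling these readings back by the unitaries gives nested orthogonal decompositions.

An {\em effect} is an operator $E$ with $0\leq E\leq\one$.

\begin{definition}\label{lift-def}
A box $P$ is {\em liftable} if there are a finite probability space $(\Omega ,\sigma )$ and,
for each input $y$ of Bob, a map $\beta_y$ from $\Omega$ to his outputs, with the following property.
For every input $x$ of Alice and every family $(E_a )$ of effects on a finite-dimensional Hilbert space,
indexed by her outputs, there are effects $(L_{\omega})_{\omega\in\Omega}$ on the same space such that
\begin{equation}\label{lift-eq}
\sum_a P(a,b|x,y)E_a =\sum_{\omega :\,\beta_y (\omega )=b}\sigma (\omega )L_{\omega}
\end{equation}
for all $y$ and $b$.
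\end{definition}

The effects $E_a$ need not commute or sum to $\one$.
It is essential that $L_{\omega}$ may depend on them nonlinearly.

The product $P\otimes P'$ of two boxes is the box whose inputs and outputs are pairs, and which runs
$P$ and $P'$ independently.

\begin{lemma}\label{convex-lemma}
Convex combinations of liftable boxes are liftable.
Every local box is liftable.
If $P$ is liftable and $D$ is deterministic, then $P\otimes D$ is liftable.
\end{lemma}

\begin{proof}
For a convex combination, take the weighted disjoint union of the probability spaces.
For a deterministic box in which Alice outputs $a(x)$, take a one-point space and $L=E_{a(x)}$.
This proves the first two claims.
For the third, keep $(\Omega ,\sigma )$ and append Bob's output from $D$ to $\beta_y$.
On the input $(x,x')$, apply \eqref{lift-eq} to the family $(E_{(a,a')})_a$,
where $a'$ is Alice's output from $D$ on $x'$.
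\end{proof}

\begin{proposition}\label{binary-prop}
Let $P$ be symmetric and liftable.
Then every box in $\W (P)$ in which one of the parties has only two outputs belongs to $\Q$.
\end{proposition}

\begin{proof}
By symmetry, we may assume that Alice's outputs are $0$ and $1$.
Fix one of her strategies.
Let $v$ be a vertex with subspace $\mathcal{H}_v$ and set of unused boxes $U$.
For tuples $\mathbf{y}=(y_j )_{j\in U}$ and $\mathbf{b}=(b_j )_{j\in U}$, set
\begin{equation*}
T_v (\mathbf{b}|\mathbf{y})
=\sum_{\ell}\Bigl(\prod_{j\in U}P\bigl( a_j (\ell ),b_j \,\big|\, x_j (\ell ),y_j \bigr)\Bigr)\Pi_{\ell},
\end{equation*}
where $\ell$ runs over the leaves with label $1$ in the subtree rooted at $v$.
We claim that there are effects $L^v_{\omega}$ on $\mathcal{H}_v$, indexed by $\omega\in\Omega^U$, such that
\begin{equation}\label{tree-eq}
T_v (\mathbf{b}|\mathbf{y})
=\sum_{\substack{\omega\in\Omega^U \\ \beta_{y_j}(\omega_j )=b_j \ (j\in U)}}
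\sigma^{\otimes U}(\omega )L^v_{\omega}
\end{equation}
for all $\mathbf{y}$ and $\mathbf{b}$.

We argue by induction from the leaves to the root.
At a leaf, $U$ is empty and we take the zero operator or the identity of $\mathcal{H}_v$.
At a measurement vertex, we take the orthogonal direct sum of the effects of the children.
Suppose that $v$ is a box vertex at which $x$ is entered into the $j$th box, and let $v_a$ be its children.
Using a prime to indicate that the $j$th coordinate is deleted, we have
\begin{equation*}
T_v (\mathbf{b}|\mathbf{y})=\sum_a P(a,b_j |x,y_j )T_{v_a}(\mathbf{b}'|\mathbf{y}').
\end{equation*}
For each $\omega'\in\Omega^{U\setminus\{ j\}}$ separately, apply Definition~\ref{lift-def} to the effects
$E_a =L^{v_a}_{\omega'}$, and call the resulting effects $L^v_{(\omega_j ,\omega')}$.
Substituting \eqref{tree-eq} for the children and then using \eqref{lift-eq}, we obtain \eqref{tree-eq} for $v$.

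Now let the parties share $\psi$ and a random $\omega\in\Omega^n$ with law $\sigma^{\otimes n}$.
Alice performs the measurement $(\one -L_{\omega},L_{\omega})$, where $L_{\omega}$ is the effect at the root of
the strategy for her input.
Bob follows his strategy, but whenever it enters $y$ into the $j$th box, he uses $\beta_y (\omega_j )$ as the output.
By \eqref{tree-eq}, the probability that Alice outputs $1$ and Bob reaches $\ell'$ equals the sum of
\eqref{leaf-eq} over her leaves with label $1$.
Bob's marginal is also correct.
To see this, take $E_a =1$ for all $a$ in \eqref{lift-eq}, on a one-dimensional space.
Summing over $b$ gives $L_{\omega}=1$ whenever $\sigma (\omega )>0$,
so the law of $\beta_y$ is Bob's marginal in $P$.

We have reproduced the given box by measurements on a finite-dimensional state with finite shared randomness.
By purification and dilation, it belongs to $\Q$.
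\end{proof}

\section{A family of boxes with two inputs}\label{box-sec}

The following lemma supplies the nonlinear choice of effects that we need.

\begin{lemma}\label{operator-lemma}
Let $(E_{\theta})_{\theta\in\Z_3}$ be effects on a finite-dimensional Hilbert space, and let
$\bar{E}=(E_0 +E_1 +E_2 )/3$.
There is a Hermitian operator $C$ such that
\begin{equation}\label{three-effects}
\frac{8\bar{E}-3E_{\theta}}{5}+C,\qquad
\frac{9\bar{E}+E_{\theta}}{10}-C,\qquad
\bar{E}-C
\end{equation}
are effects for every $\theta\in\Z_3$.
\end{lemma}

\begin{proof}
For $u\in [0,1]$, put $m(u)=\min\{ u,1-u\}$ and
\begin{equation*}
h(u)=\frac{4}{5}(1-2u)\frac{m(u)}{1+m(u)}.
\end{equation*}
We take $C=h(\bar{E})$.
Since $h(1-u)=-h(u)$, replacing every $E_{\theta}$ by $\one -E_{\theta}$ replaces each operator $L$ in
\eqref{three-effects} by $\one -L$.
It therefore suffices to show that these operators are positive semidefinite.
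For the second and the third, this follows from $h(u)\leq 4u/5$.

For the first, we show that
\begin{equation}\label{harmonic-ineq}
E_{\theta}\leq 4\bar{E}(\one +\bar{E})^{-1}.
\end{equation}
By continuity, we may assume that all three effects are invertible.
Inversion reverses the operator order, so the inequalities $E_{\theta}\leq\one$ and $E_{\theta}\leq 3\bar{E}$ give
$E_{\theta}^{-1}\geq\one$ and $E_{\theta}^{-1}\geq\bar{E}^{-1}/3$.
Averaging these with weights $1/4$ and $3/4$, we get $E_{\theta}^{-1}\geq (\one +\bar{E}^{-1})/4$.
A second inversion gives \eqref{harmonic-ineq}.

It follows from \eqref{harmonic-ineq} that $(8\bar{E}-3E_{\theta})/5\geq -g(\bar{E})$, where
\begin{equation*}
g(u)=\frac{12u}{5(1+u)}-\frac{8u}{5}=\frac{4}{5}(1-2u)\frac{u}{1+u}.
\end{equation*}
We have $h=g$ on $[0,1/2]$.
On $[1/2,1]$ we have $h\geq g$, because $1-2u\leq 0$ and $m(u)\leq u$ there.
Hence $C\geq g(\bar{E})$, and the first operator is positive semidefinite.
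\end{proof}

We now consider boxes in which each party has the inputs $0$ and $1$.
On the input $0$, the output is either a pair in $\Z_3 \times\{ 0,1\}$ or a single element of $\Z_3$.
On the input $1$, it is an element of $\Z_3$.
For $r\in\{ A,B\}$, $\theta ,c\in\Z_3$ and $s\in\{ 0,1\}$, let $D_{r,\theta ,s,c}$ be the deterministic box
with the following outputs, where the {\em leader} is Alice if $r=A$ and Bob if $r=B$.
\begin{equation*}
\begin{array}{c|cc}
 & \text{input }0 & \text{input }1\\ \hline
\text{leader} & (\theta ,s) & c\\
\text{other party} & \theta & -\theta -s
\end{array}
\end{equation*}
Define $d:\Z_3 \to\mathbb{R}$ by $d(0)=2/3$ and $d(1)=d(2)=-1/3$.
For $|t|\leq 1/10$, set
\begin{equation*}
\kappa_t (c|\theta ,0)=\frac{1}{3}-t\,d(c-\theta ),\qquad
\kappa_t (c|\theta ,1)=\frac{1}{3}+\Bigl( t-\frac{1}{2}\Bigr) d(c-\theta ).
\end{equation*}
Then $\sum_c \kappa_t (c|\theta ,s)=1$.
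Moreover,
\begin{equation}\label{kappa-eq}
\kappa_t (\theta |\theta ,1)=\frac{2t}{3},\qquad
\text{and all other values of $\kappa_t$ are positive.}
\end{equation}
We define
\begin{equation*}
H_t =\frac{1}{6}\sum_{\theta ,s,c}\kappa_t (c|\theta ,s)D_{A,\theta ,s,c},\qquad
G_t =\frac{1}{2}\bigl( H_t +H_t^{\top}\bigr) .
\end{equation*}

\begin{proposition}\label{G-prop}
If $|t|\leq 1/20$, then $G_t$ is a symmetric and liftable box.
\end{proposition}

\begin{proof}
We have $H_t =H_0 +tV$, where
\begin{equation*}
V=\frac{1}{6}\sum_{\theta ,s,c}(2s-1)d(c-\theta )D_{A,\theta ,s,c}.
\end{equation*}
Summation over $c$ shows that $V$ vanishes when $x=0$, and summation over $s$ shows that it vanishes when
$(x,y)=(1,0)$.
At the remaining pair of inputs,
\begin{equation*}
V(a,b|1,1)=\frac{d(a+b+1)-d(a+b)}{6}.
\end{equation*}
The box $H_0$ is local by \eqref{kappa-eq}, and the terms with $s=0$ give $H_0 (a,b|1,1)\geq 1/18$.
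Since the entries of $V$ have absolute value at most $1/6$, those of $H_t$ are nonnegative for $|t|\leq 1/10$.
Being an affine combination of deterministic boxes, $H_t$ is then a box.

The formula for $V$ also shows that $V^{\top}=V$.
Thus the whole perturbation can be moved to one of the two summands of $G_t$:
\begin{equation*}
G_t =\frac{1}{2}\bigl( H_{2t}+H_0^{\top}\bigr) .
\end{equation*}
The boxes $H_0^{\top}$ and $H_{1/10}$ are local, and $H_{2t}$ is a convex combination of $H_{1/10}$ and $H_{-1/10}$.
By Lemma~\ref{convex-lemma}, it remains to prove that $H_{-1/10}$ is liftable.

Let $\Omega =\Z_3 \times\{ 0,1\}$ with the uniform measure, and put
$\beta_0 (\theta ,s)=\theta$ and $\beta_1 (\theta ,s)=-\theta -s$.
For $x=0$, the effects $L_{\theta ,s}=E_{(\theta ,s)}$ satisfy \eqref{lift-eq}.
For $x=1$, the equation \eqref{lift-eq} is satisfied by the operators
$M_{\theta ,s}=\sum_c \kappa_{-1/10}(c|\theta ,s)E_c$, that is, by
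\begin{equation*}
M_{\theta ,0}=\frac{9\bar{E}+E_{\theta}}{10},\qquad
M_{\theta ,1}=\frac{8\bar{E}-3E_{\theta}}{5}.
\end{equation*}
Every nonempty fibre of $\beta_0$ or $\beta_1$ consists of one point with $s=0$ and one point with $s=1$.
Hence \eqref{lift-eq} is also satisfied by $L_{\theta ,0}=M_{\theta ,0}-C$ and $L_{\theta ,1}=M_{\theta ,1}+C$,
for any operator $C$.
By Lemma~\ref{operator-lemma}, we can choose $C$ so that these are effects.
\end{proof}

\section{Proof of Theorem~\ref{main-th}}\label{proof-sec}

We need the definition of $\Q^k$ and a classical lower bound for sums of squares.

\begin{definition}[\cite{NPA}]\label{NPA-def}
Consider the universal unital $*$-algebra generated by projective measurements $(A_{a|x})_a$ and $(B_{b|y})_b$
such that every $A_{a|x}$ commutes with every $B_{b|y}$.
A box $R$ belongs to $\Q^k$ if there is a Hermitian linear functional $\mathcal{L}$ on this algebra such that
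$\mathcal{L}(1)=1$, $\mathcal{L}(A_{a|x}B_{b|y})=R(a,b|x,y)$, and $\mathcal{L}(p^*p)\geq 0$ for every polynomial $p$
of degree at most $k$ in the generators.
\end{definition}

We write $\E_z$ for the uniform average over $z\in\{\pm 1\}^N$.

\begin{theorem}[Grigoriev \cite{Gr}, Laurent \cite{La}; see also \cite{KM}]\label{GL-th}
For every odd $N\geq 3$, there is a function $\xi :\{\pm 1\}^N \to\mathbb{R}$ such that
\begin{equation*}
\E_z \,\xi (z)=1,\qquad \E_z \,\xi (z)(z_1 +\cdots +z_N )^2 =0,
\end{equation*}
and $\E_z \,\xi (z)|p(z)|^2 \geq 0$ for every polynomial $p$ of degree at most $(N-1)/2$.
\end{theorem}

The usual statement provides a linear functional on the polynomial functions of degree at most $N-1$ on the cube.
We obtain $\xi$ as the density of any real linear extension of this functional.

Fix $k$, let $N=4k+1$, and take $\xi$ as in Theorem~\ref{GL-th}.
Put $\varepsilon =1/(20\max |\xi |)$.
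Throughout this section, $S$, $T$ and $K$ denote subsets of $\{ 1,\ldots ,N\}$ with at most two elements.
For $z\in\{\pm 1\}^N$, let $D'_z$ be the deterministic box in which either party, on the input $S$,
outputs $z_S =(z_i )_{i\in S}$.
Our box is
\begin{equation}\label{P-def}
P=\E_z \bigl[ G_{\varepsilon\xi (z)}\otimes D'_z \bigr] .
\end{equation}
Its inputs have the form $(0,S)$ or $(1,S)$.
An output consists of an output of $G_t$, which we call the {\em answer}, and a reported value of $z_i$ for each $i\in S$.

Let $\Gamma$ be the set of all tuples $\gamma =(r,\theta ,s,c,z)$, and put $D_{\gamma}=D_{r,\theta ,s,c}\otimes D'_z$.
Expanding \eqref{P-def}, we get
\begin{equation}\label{signed-eq}
P=\sum_{\gamma\in\Gamma}\mu (\gamma )D_{\gamma},\qquad
\mu (\gamma )=\frac{\kappa_{\varepsilon\xi (z)}(c|\theta ,s)}{12\cdot 2^N}.
\end{equation}
Here $\mu$ is a signed measure of total mass $1$.

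\begin{lemma}\label{NPA-lemma}
$\W (P)\subseteq\Q^k$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be the space of complex functions on $\Gamma$ that are polynomials of degree at most $2k$ in $z$
for each fixed $(r,\theta ,s,c)$.
The Hermitian form $\sum_{\gamma}\mu (\gamma )\overline{f(\gamma )}g(\gamma )$ is positive semidefinite on $\mathcal{F}$.
Indeed, fix $(r,\theta ,s,c)$.
By \eqref{kappa-eq}, the function $z\mapsto\mu (r,\theta ,s,c,z)$ is either positive or a positive multiple of $\xi$,
and in the second case Theorem~\ref{GL-th} applies.
Consequently, the form defined by $\mu^{\otimes n}$ is positive semidefinite on $\mathcal{F}^{\otimes n}$ for every $n$.

Since $P$ is symmetric, every $R\in\W (P)$ is produced from some number $n$ of copies of $P$ and a vector $\psi$.
For $\boldsymbol{\gamma}\in\Gamma^n$ and a leaf $\ell$ of a strategy, let $e_{\ell}(\boldsymbol{\gamma})$ be $1$ if,
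for every $j$, the box $D_{\gamma_j}$ gives the output recorded in $\ell$ on the input recorded in $\ell$.
Let it be $0$ otherwise.
Then $e_{\ell}$ is a product of $n$ functions, the $j$th of which depends only on $\gamma_j$ and has degree at most $2$
in its component $z$.

For an input $x$ of $R$, consider the operators $\sum_{\ell}e_{\ell}(\boldsymbol{\gamma})\Pi_{\ell}$,
where the sum runs over the leaves with a given label in Alice's strategy for $x$.
They form a projective measurement on $\mathcal{H}_A$, and Bob's strategies give projective measurements on
$\mathcal{H}_B$ in the same way.
We obtain a $*$-representation $\pi_{\boldsymbol{\gamma}}$ of the algebra in Definition~\ref{NPA-def}.
Set
\begin{equation*}
\mathcal{L}(p)=\sum_{\boldsymbol{\gamma}\in\Gamma^n}\mu^{\otimes n}(\boldsymbol{\gamma})
\langle\psi ,\pi_{\boldsymbol{\gamma}}(p)\psi\rangle .
\end{equation*}
This functional is Hermitian and unital, and it reproduces $R$ by \eqref{leaf-eq} and \eqref{signed-eq}.
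If $p$ has degree at most $k$, then each coordinate of $\pi_{\boldsymbol{\gamma}}(p)\psi$ in a fixed orthonormal basis
belongs to $\mathcal{F}^{\otimes n}$ as a function of $\boldsymbol{\gamma}$.
Hence
$\mathcal{L}(p^*p)=\sum_{\boldsymbol{\gamma}}\mu^{\otimes n}(\boldsymbol{\gamma})\|\pi_{\boldsymbol{\gamma}}(p)\psi\|^2 \geq 0$.
\end{proof}

We call a box with the same inputs and outputs as $P$ {\em consistent} if the following hold with probability $1$.
\begin{enumerate}
\item[(C1)]
If both parties report $z_i$, then they report the same value.
\item[(C2)]
On the inputs $(0,S)$ and $(0,T)$, exactly one party answers with a pair $(\theta ,s)$, and the other answers $\theta$.
\item[(C3)]
If one party answers $(\theta ,s)$ on the input $(0,S)$ and the other has the input $(1,T)$,
then the other answers $-\theta -s$.
\end{enumerate}
These conditions say that certain entries of the box vanish.
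Every $D_{\gamma}$ is consistent, so $P$ is consistent by \eqref{signed-eq}.

\begin{lemma}\label{rigid-lemma}
Every consistent box in $\Qc$ is local.
\end{lemma}

\begin{proof}
Take a representation \eqref{quantum-eq}, and let $\mathfrak{A}$ and $\mathfrak{B}$ be the unital algebras generated by
the projections of Alice and of Bob.
We repeatedly use the following fact.
If an event of Alice with projection $A$ implies, with probability $1$, an event of Bob with projection $B$,
then $\| (\one -B)A\psi\|^2 =0$, so that $BA\psi =A\psi$.
If each of the two events implies the other, then $A\psi =B\psi$.

For $\lambda =(\theta ,s)$, let $A^S_{\lambda}$ and $B^S_{\lambda}$ be the projections of Alice and Bob for the
answer $\lambda$ on the input $(0,S)$.
Put $u_{\lambda}=A^{\emptyset}_{\lambda}\psi$ and $v_{\lambda}=B^{\emptyset}_{\lambda}\psi$.
By (C2),
\begin{equation}\label{psi-eq}
\psi =\sum_{\lambda}u_{\lambda}+\sum_{\lambda}v_{\lambda}.
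\end{equation}
Let $B'$ be Bob's projection for the answer $\theta$ on $(0,\emptyset )$, and let $B''$ be his projection for the answer
$-\theta -s$ on $(1,\emptyset )$.
By (C2) we have $B'\psi =A^S_{(\theta ,0)}\psi +A^S_{(\theta ,1)}\psi$, and then (C3) gives $B''B'\psi =A^S_{\lambda}\psi$.
Thus $A^S_{\lambda}\psi =u_{\lambda}$ for every $S$.

Let $Z^A_i$ and $Z^B_i$ be the $\pm 1$-valued observables with which the parties report $z_i$ on the input $(0,\{ i\})$.
If $Z$ is the observable with which Bob reports $z_i$ on any of his inputs, then $Z\psi =Z^A_i \psi =Z^B_i \psi$ by (C1).
Therefore
\begin{equation}\label{agree-eq}
Z=Z^B_i \quad\text{on }\mathfrak{A}\psi .
\end{equation}
The operators $Z^A_i$ and $A^{\{ i\}}_{\lambda}$ come from the same measurement, so they commute.
It follows that
\begin{equation*}
Z^B_i u_{\lambda}=A^{\{ i\}}_{\lambda}Z^B_i \psi =A^{\{ i\}}_{\lambda}Z^A_i \psi =Z^A_i u_{\lambda}.
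\end{equation*}
Hence the subspace $\mathfrak{A}u_{\lambda}$ of $\mathfrak{A}\psi$ is invariant under every $Z^B_i$.
By \eqref{agree-eq}, the restrictions of $Z^B_i$ and $Z^B_j$ to this subspace agree with those of two observables
from the single measurement $(0,\{ i,j\})$, so these restrictions commute.
We can therefore write $u_{\lambda}=\sum_z u_{\lambda ,z}$, where
\begin{equation*}
u_{\lambda ,z}=\prod_{i=1}^N \frac{\one +z_i Z^B_i}{2}\,u_{\lambda}\in\mathfrak{A}u_{\lambda},\qquad
Z^B_i u_{\lambda ,z}=z_i u_{\lambda ,z}.
\end{equation*}

By (C2) and (C3), Bob's projections for the answer $\theta$ on $(0,T)$ and for the answer $-\theta -s$ on $(1,T)$
fix $u_{\lambda}$, and hence every vector of $\mathfrak{A}u_{\lambda}$.
Together with \eqref{agree-eq}, this shows that $u_{\lambda ,z}$ is fixed by his projections for the output
$(\theta ,z_T )$ on $(0,T)$ and for the output $(-\theta -s,z_T )$ on $(1,T)$.
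It is annihilated by the projections for all other outputs.
These outputs together determine $(\lambda ,z)$.

In the same way, $v_{\lambda}$ is the sum of the vectors
$v_{\lambda ,z}=\prod_i \frac{1}{2}(\one +z_i Z^A_i )v_{\lambda}$,
which have the corresponding properties for Alice's projections.
The projection $B^{\emptyset}_{\lambda}$ fixes $v_{\lambda ,z}$ and annihilates every $u_{\lambda',z'}$.
Thus $\langle u_{\lambda',z'},v_{\lambda ,z}\rangle =0$.

Let $A$ and $B$ be projections for an output of Alice and an output of Bob.
We expand $\langle\psi ,AB\psi\rangle$ using \eqref{psi-eq} and the above decompositions, and claim that all cross terms vanish.
If $u=u_{\lambda ,z}$ and $u'=u_{\lambda',z'}$ have different indices, then some projection $\tilde{B}\in\mathfrak{B}$
fixes $u$ and annihilates $u'$.
Hence $\langle u,Au'\rangle =\langle u,A\tilde{B}u'\rangle =0$, and $\langle u,ABu'\rangle =0$ because $Bu'\in\{ 0,u'\}$.
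The same argument applies to two of the vectors $v_{\lambda ,z}$.
For $u=u_{\lambda ,z}$ and $v=v_{\lambda',z'}$, the number $\langle u,ABv\rangle =\langle Bu,Av\rangle$ is a multiple of
$\langle u,v\rangle =0$.
This proves the claim, and so
\begin{equation*}
\langle\psi ,AB\psi\rangle
=\sum_{\lambda ,z}\langle u_{\lambda ,z},ABu_{\lambda ,z}\rangle
+\sum_{\lambda ,z}\langle v_{\lambda ,z},ABv_{\lambda ,z}\rangle .
\end{equation*}
Each summand is a nonnegative multiple of a box in which one party is deterministic.
Such a box is the product of its marginals, and is therefore local.
\end{proof}

The proof of the next lemma uses residues modulo $3$ in the manner of the Bell inequalities in \cite{CGLMP,BKP}.

\begin{lemma}\label{nonlocal-lemma}
$P$ is not local.
\end{lemma}

\begin{proof}
Let $D$ be a consistent deterministic box.
By (C1), (C2) and (C3), it has a well-defined leader $r$ and well-defined values $\theta$, $s$ and $z$.
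It behaves like $D_{(r,\theta ,s,c,z)}$, except that the leader's answer $c_S$ on the input $(1,S)$ may depend on $S$.
Let $a_S$ and $b_T$ be the answers of Alice and Bob on $(1,S)$ and $(1,T)$.
Writing $[e]\in\{ 0,1,2\}$ for the representative of $e\in\Z_3$, we define
\begin{equation*}
F_{S,T}(D)=[a_S +b_T ]-1_{\{ r=A\}}[a_S -\theta ]-1_{\{ r=B\}}[b_T -\theta ]+s.
\end{equation*}
The integer $[e-s]-[e]+s$ equals $3$ if $s=1$ and $e=0$, and it equals $0$ otherwise.
Hence
\begin{equation}\label{F-eq}
F_{S,T}(D)=
\begin{cases}
3\cdot 1_{\{ s=1,\ c_S =\theta\}} & \text{if }r=A,\\
3\cdot 1_{\{ s=1,\ c_T =\theta\}} & \text{if }r=B.
\end{cases}
\end{equation}
In particular, $F=F_{\emptyset ,\emptyset}$ is nonnegative, and for every $K$ we have
\begin{equation}\label{inclusion-eq}
F=F_{K,\emptyset}+F_{\emptyset ,K}-F_{K,K}.
\end{equation}

Put $\chi_K (z)=\prod_{i\in K}z_i$, and suppose that $S\cup T=K$.
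Each of the four terms of $F_{S,T}(D)\chi_K (z)$ is a fixed function of the outputs of $D$ on a single pair of inputs.
These pairs are, in order,
\begin{equation*}
\bigl( (1,S),(1,T)\bigr) ,\quad \bigl( (1,S),(0,K)\bigr) ,\quad
\bigl( (0,K),(1,T)\bigr) ,\quad \bigl( (0,K),(0,K)\bigr) .
\end{equation*}
Thus $F_{S,T}(D)\chi_K (z)$ is a linear function of the entries of $D$.
By \eqref{inclusion-eq}, so is $F(D)\chi_K (z)$.

The function $\varphi (z)=(z_1 +\cdots +z_N )^2 -1$ is a linear combination of the $\chi_K$, and it is nonnegative because $N$ is odd.
We conclude that there is a linear functional $\mathcal{B}$ such that
\begin{equation*}
\mathcal{B}(D)=F(D)\varphi (z)\geq 0
\end{equation*}
for every consistent deterministic box $D$.
If $P$ were local, then only consistent deterministic boxes could occur in its decomposition,
and we would have $\mathcal{B}(P)\geq 0$.
On the other hand, \eqref{signed-eq}, \eqref{F-eq}, \eqref{kappa-eq} and Theorem~\ref{GL-th} give
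\begin{equation*}
\mathcal{B}(P)
=\E_z \sum_{r,\theta}\frac{1}{12}\cdot\frac{2\varepsilon\xi (z)}{3}\cdot 3\varphi (z)
=\varepsilon\,\E_z \,\xi (z)\varphi (z)=-\varepsilon <0. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-th}]
The box $P$ in \eqref{P-def} is symmetric and liftable by Proposition~\ref{G-prop} and Lemma~\ref{convex-lemma}.
So Proposition~\ref{binary-prop} gives $\mathrm{(i)}$.
Lemma~\ref{NPA-lemma} gives $\mathrm{(ii)}$, and Lemmas~\ref{rigid-lemma} and~\ref{nonlocal-lemma} give $\mathrm{(iii)}$.
\end{proof}

\begin{remark}
The box $G_{-1/20}$, which has only two inputs per party, already satisfies $\mathrm{(i)}$ and $\mathrm{(iii)}$.
Indeed, the proofs of Lemmas~\ref{rigid-lemma} and~\ref{nonlocal-lemma} apply with the variable $z$ omitted and $\varphi =1$,
and they give $\mathcal{B}(G_t )=t$.
The variable $z$ is needed only for $\mathrm{(ii)}$.
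\end{remark}

To pass from two outcomes to arbitrary messages, we use Frenkel's formula \cite{Fr} in the form given in \cite{HT}.
It states that the relative entropy $D(\rho\|\tau )=\Tr\rho (\ln\rho -\ln\tau )$ of two density matrices satisfies
\begin{equation}\label{Frenkel-eq}
D(\rho\|\tau )=\int_1^{\infty}\Bigl(\frac{\Tr (\rho -u\tau )_+}{u}+\frac{\Tr (\tau -u\rho )_+}{u^2}\Bigr)\,du,
\end{equation}
where the subscript denotes the positive part.

\begin{proof}[Proof of Corollary~\ref{main-coro}]
Let $P$ be given by Theorem~\ref{main-th} with $k=2$, and put $\mathcal{S}=\W (P)$.

$\mathrm{(i)}$
By Theorem~\ref{NGHA-th}, only information causality remains to be checked.
We use natural logarithms.
Let $R\in\mathcal{S}$ and a channel $q(m'|m)$ be as in Definition~\ref{IC-def}.
Consider the box in which Alice receives $x$ and a set $U$ of messages, enters $x$ into $R$,
and outputs only whether $M\in U$.
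This box belongs to $\W (P)$, and hence to $\Q$ by Theorem~\ref{main-th}~$\mathrm{(i)}$.
Let $\tau$ be Bob's reduced state in a quantum model for it, and let $\rho_{x,U}$ be his unnormalized state
when Alice's output is affirmative.
Then
\begin{equation}\label{steer-eq}
0\leq\rho_{x,U}\leq\tau ,\qquad
\Tr (\rho_{x,U}B_{b|y})=\sum_{m\in U}R(m,b|x,y),
\end{equation}
where $(B_{b|y})_b$ are Bob's measurements.
In particular, $\Tr\rho_{x,U}=\pi_x (U)$, where $\pi_x$ is the law of $M$ given $X=x$.

Fix $x$ and $m'$ that occur together with positive probability.
Let $\pi_{x,m'}$ be the law of $M$ given $X=x$ and $M'=m'$.
Then $\pi_{x,m'}=f\pi_x$, where $f(m)=q(m'|m)/\Pr (M'=m'\mid X=x)$.
Define
\begin{equation*}
\rho =\rho^{x,m'}=\int_0^{\infty}\rho_{x,\{ f>w\}}\,dw.
\end{equation*}
By \eqref{steer-eq}, this is a density matrix with $\Tr (\rho B_{b|y})=\sum_m f(m)R(m,b|x,y)$.
Thus the measurement with $y=(i,m')$ on $\rho$ reproduces the law of $Y_i$ given $X=x$ and $M'=m'$.

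For every $u>0$, the first part of \eqref{steer-eq} gives $\rho -u\tau\leq\int_u^{\infty}\rho_{x,\{ f>w\}}\,dw$.
The right-hand side is positive semidefinite, so
\begin{equation*}
\Tr (\rho -u\tau )_+ \leq\int_u^{\infty}\pi_x (f>w)\,dw=\sum_m \bigl(\pi_{x,m'}(m)-u\pi_x (m)\bigr)_+ .
\end{equation*}
We also have $\Tr (\tau -u\rho )_+ =1-u+u\Tr (\rho -u^{-1}\tau )_+$, and the same identity holds for probability vectors.
Therefore both terms of the integrand in \eqref{Frenkel-eq} are bounded by the corresponding terms for
$(\pi_{x,m'},\pi_x )$.
This yields
\begin{equation}\label{D-ineq}
D(\rho^{x,m'}\|\tau )\leq D(\pi_{x,m'}\|\pi_x ).
\end{equation}

Let $\mathsf{B}$ be a quantum register that is in the state $\rho^{x,m'}$ when $X=x$ and $M'=m'$.
For any ensemble, the average relative entropy to a fixed state is smallest when that state is the mean of the ensemble.
Hence \eqref{D-ineq} gives
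\begin{equation*}
I(X:\mathsf{B}\mid M')\leq\E\,D(\rho^{X,M'}\|\tau )\leq\E\,D(\pi_{X,M'}\|\pi_X )=I(M:M'\mid X).
\end{equation*}
By data processing and the chain rule, the left-hand side of \eqref{IC-ineq} is at most
\begin{align*}
\sum_{i=1}^n I(X_i :\mathsf{B}M'\mid X_1 ,\ldots ,X_{i-1})
&=I(X:M')+I(X:\mathsf{B}\mid M')\\
&\leq I(XM:M')=I(M:M').
\end{align*}

$\mathrm{(ii)}$
We use the standard device of guessing the message (see, for example, \cite{LLR}).
Since $\mathcal{S}$ is closed under wirings and under exchange of the parties, we may describe the protocol by one box
$R\in\mathcal{S}$.
Alice enters $x$ and sends her output $M\in\{ 0,1\}^m$, and Bob enters $(y,M)$.
His output has the law $p(b|x,y)=\sum_w R(w,b|x,(y,w))$.

Now let the parties share a uniform $w\in\{ 0,1\}^m$.
Alice enters $x$ and declares success if her output equals $w$, and Bob enters $(y,w)$.
The resulting box belongs to $\Q$ by Theorem~\ref{main-th}~$\mathrm{(i)}$.
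The probability that Alice succeeds and Bob obtains $b$ is $2^{-m}p(b|x,y)$.
The parties run $2^m \lceil\ln (1/\delta )\rceil$ independent copies of this quantum box.
Alice sends the index of her first success, or an arbitrary index if there is none, and Bob uses his output from that copy.
With probability at least $1-\delta$ there is a success, and conditionally on this event his output has the law $p(\cdot |x,y)$.
\end{proof}

\section{Proof of Theorem~\ref{divisible-th}}\label{divisible-sec}

Let $e_{\theta}$ $(\theta\in\Z_3 )$, $e_*$ and $f_a$ $(a\in\Z_3 )$ be the rank-one projections onto the vectors of an
orthonormal basis of $\mathbb{C}^7$.
Let $\Delta$ be the channel that measures in this basis, prepares $e_{\theta}$ on the outcome $e_{\theta}$,
and prepares $e_0$ on each of the other four outcomes.
Then $\Delta^2 =\Delta$.
Write $\Delta (X)=\sum_{\theta}p_{\theta}(X)e_{\theta}$, and define the channels
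\begin{equation*}
\Theta (X)=(\Tr X)e_* ,\qquad
\Phi =\frac{\Delta +\Theta}{2},\qquad
\Psi (X)=\sum_{\theta ,a}p_{\theta}(X)\nu (a|\theta )f_a ,
\end{equation*}
where $\nu (\theta |\theta )=2/15$ and $\nu (a|\theta )=13/30$ for $a\neq\theta$.

\begin{lemma}\label{channel-lemma}
We have $\| (\Psi\otimes\id_n )(X)\|_1 \leq\| (\Phi\otimes\id_n )(X)\|_1$ for every $n$ and every Hermitian $X$.
However, there is no positive trace-preserving map $V$ with $\Psi =V\Phi$.
\end{lemma}

\begin{proof}
Write $(\Delta\otimes\id_n )(X)=\sum_{\theta}e_{\theta}\otimes X_{\theta}$.
Let $E_a$ be the projection onto the positive spectral subspace of $\sum_{\theta}\nu (a|\theta )X_{\theta}$.
Let $L_{\theta}$ and $L_*$ be the first and the third effect in \eqref{three-effects}.
Then
\begin{equation*}
\sum_a \nu (a|\theta )E_a =\frac{13\bar{E}-3E_{\theta}}{10}=\frac{L_{\theta}+L_*}{2}.
\end{equation*}
It follows that
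\begin{align*}
\| (\Psi\otimes\id_n )(X)\|_1
&=\sum_{\theta ,a}\nu (a|\theta )\Tr X_{\theta}(2E_a -\one )\\
&=\frac{1}{2}\sum_{\theta}\Tr X_{\theta}(2L_{\theta}-\one )+\frac{1}{2}\sum_{\theta}\Tr X_{\theta}(2L_* -\one )\\
&\leq\frac{1}{2}\sum_{\theta}\| X_{\theta}\|_1 +\frac{1}{2}\Bigl\|\sum_{\theta}X_{\theta}\Bigr\|_1
=\| (\Phi\otimes\id_n )(X)\|_1 .
\end{align*}

Suppose that $\Psi =V\Phi$ with $V$ positive and trace-preserving.
Then $0\leq V(e_* )\leq 2\Psi (e_{\theta})$ for every $\theta$.
Thus $V(e_* )$ is supported on the range of $f_0 +f_1 +f_2$, and $\Tr f_{\theta}V(e_* )\leq 4/15$ for every $\theta$.
This gives $\Tr V(e_* )\leq 4/5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{divisible-th}]
Put $\Lambda_0 =\id$, $\Lambda_1 =\Delta$, $\Lambda_2 =\Phi$ and $\Lambda_t =\Psi$ for $t\geq 3$,
and interpolate linearly on $[0,1]$, $[1,2]$ and $[2,3]$.
For $0\leq s\leq t\leq 1$, we have $\Lambda_t =(\alpha\,\id +(1-\alpha )\Delta )\Lambda_s$ for some $\alpha\in [0,1]$.
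For $1\leq s\leq t\leq 2$, the same holds with $\Theta$ in place of $\Delta$.
Hence $\| (\Lambda_t \otimes\id_n )(X)\|_1$ is nonincreasing on $[0,2]$.
The outputs of $\Phi$ and $\Psi$ have orthogonal supports, so this norm is an affine function of $t$ on $[2,3]$.
It is nonincreasing there by Lemma~\ref{channel-lemma}.
By the same lemma, no channel $V$ satisfies $\Lambda_3 =V\Lambda_2$.
\end{proof}

\end{document}
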